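\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\FF}{{\cal F}}
\newcommand{\PP}{{\cal P}}
\newcommand{\eps}{{\varepsilon}}
\begin{document}
\title{Implicit representation, enumeration and tangencies of pseudo-segments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of pseudo-segments is a collection of arcs in the plane, any two of which are disjoint or meet in a single crossing. We show that the optimal size of adjacency labels for intersection graphs of $n$ pseudo-segments is $n^{1/3}$, up to a factor of $2^{O(\log^* n)}$. It follows that there are $2^{n^{4/3+o(1)}}$ such graphs. This improves Kyn\v{c}l's bound $2^{O(n^{3/2}\log n)}$ and matches, in the exponent, a construction of Fox, Pach and Suk. We also show that $n$ arcs, any two having at most one common point and no three having any, form $O(n^{4/3}\log^{1/3}n)$ touching pairs. This is optimal apart from the logarithmic factor. The arcs are not assumed to be monotone. The main tool is a cutting lemma for arbitrary arcs that pairwise meet at most once.
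\end{abstract}

\section{Introduction}

Let $\FF$ be a family of graphs that is hereditary, that is, closed under deleting vertices. Write $\FF_n$ for the set of its members on the vertex set $\{1,\dots,n\}$. The function $|\FF_n|$ is the speed of $\FF$. In an implicit representation of size $\ell$, the vertices of each graph in $\FF_n$ receive labels of $\ell$ bits, and a single rule, common to all these graphs, decides from two labels whether their owners are adjacent \cite{KNR}. No computational restrictions are imposed here. Since the labels determine the graph,
\begin{equation}\label{e1}
\ell\ \ge\ \frac{\log|\FF_n|}{n}.
\end{equation}
All logarithms are binary, and $\log^*$ is the iterated logarithm.

Bonamy, Esperet, Groenland and Scott \cite{BEGS} showed that (\ref{e1}) gives the right answer asymptotically when the speed is $2^{\Omega(n^2)}$. For sparser families it can be far from the truth, as shown by Hatami and Hatami \cite{HH}. Alon \cite{Al} proved that speed $2^{o(n^2)}$ always guarantees labels of size $O(n^{1-\eps})$ for some $\eps>0$, and drew attention to intersection graphs of geometric objects such as segments. For segments, Cardinal and Sharir \cite{CS} obtained labels of size $O(n^{1/3+\eps})$ by polynomial partitioning.

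Here we consider the topological version of this family. A finite collection of simple arcs in the plane is \emph{$1$-intersecting} if any two of them have at most one common point, this point is interior to both, and no point lies on three of them. At a common point the two arcs either cross or touch. If no two touch, the arcs are \emph{pseudo-segments}. Let $\PP$ be the family of intersection graphs of pseudo-segments.

Already the speed of $\PP$ has been the subject of several papers. Pach and T\'oth \cite{PT} showed that it is $2^{o(n^2)}$, and Kyn\v{c}l \cite{Ky} improved this to $2^{O(n^{3/2}\log n)}$. Fox, Pach and Suk \cite{FPS} proved the lower bound $2^{\Omega(n^{4/3})}$, and improved the upper bound in the special case of $x$-monotone arcs. To the best of our knowledge, Kyn\v{c}l's bound has remained the best one in general. We determine the exponent of the speed and that of the label size.

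\begin{theo}\label{t11}
The minimum size of an implicit representation of $\PP_n$ is at least $\Omega(n^{1/3})$ and at most $n^{1/3}2^{O(\log^* n)}$. Moreover,
$$\Omega(n^{4/3})\ \le\ \log|\PP_n|\ \le\ n^{4/3}2^{O(\log^* n)}.$$
\end{theo}

The lower bounds come from \cite{FPS}, and our contribution is the upper bounds. Thus $\PP$ is a natural family of intermediate speed for which (\ref{e1}) is essentially tight.

To allow touching arcs one has to bound the number of touching pairs, which is an old problem in its own right. It follows from the work of Pach and Sharir \cite{PS} that $n$ arcs in a $1$-intersecting family can form $\Omega(n^{4/3})$ such pairs, and that $x$-monotone ones form $O(n^{4/3}\log^{2/3}n)$. For general arcs, Keszegh and P\'alv\"olgyi \cite{KP} proved the bound $O(n^{7/4})$. The best bounds we are aware of are those of Ackerman and Keszegh \cite{AK}, namely $O(n^{5/3})$ in general and $O(n^{4/3}\log^{1/3}n)$ in the $x$-monotone case. We show that monotonicity is not needed.

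\begin{theo}\label{t12}
Every $1$-intersecting family of $n$ arcs has $O(n^{4/3}\log^{1/3}n)$ touching pairs. The intersection graphs of such families have an implicit representation of size $O(n^{1/3}\log^{4/3}n)$.
\end{theo}

Arrangements of monotone curves can be decomposed into simple cells by vertical segments, and algebraic ones by polynomials. Neither tool applies to arbitrary arcs, which may spiral around each other. Our substitute is Lemma \ref{l24}. It is proved with planar separators, which were applied to arrangements of curves in \cite{FP} and to the construction of cuttings in \cite{HKS}. The point is to make all the cells simply connected while increasing the number of crossings by only a constant factor. This is done by a ball-growing argument, in the spirit of the spanning trees with few crossings used in \cite{Al} and \cite{Ky}. Given the lemma, we alternate primal and dual cuttings, as in Matou\v{s}ek's algorithm for Hopcroft's problem \cite{Ma} and in \cite{CS}. The proof of Theorem \ref{t12} follows the strategy of \cite{CEGSW} and \cite{PS}.

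\section{Proofs}

We work on the sphere. The union of a $1$-intersecting family is a plane graph, so we may assume that all arcs are polygonal. Auxiliary paths are also polygonal and, unless stated otherwise, in general position with respect to the arcs.

\subsection{Cutting the sphere into discs}

\begin{lemma}\label{l21}
Suppose that the arcs of a $1$-intersecting family meet a connected open set $\Omega$ in altogether $k$ maximal subarcs. Then any two points of $\Omega$ that lie on no arc can be joined inside $\Omega$ by a path crossing the arcs at most $7k$ times.
\end{lemma}

\noindent{\bf Proof:}
Start with any path in $\Omega$ between the two points. Let $U$ be the first connected component of the union of the subarcs that this path meets, and suppose that $U$ consists of $k'$ subarcs. Let $x$ and $y$ be the first and last points of the path in $U$.

Take a shortest sequence $\pi_1,\dots,\pi_l$ of subarcs with $x\in\pi_1$ and $y\in\pi_l$ in which consecutive members intersect. By minimality, every subarc meets at most three of the $\pi_i$. Following the $\pi_i$ therefore gives a simple path from $x$ to $y$ in $U$ through at most $3k'$ intersection points. Replace the part of the original path between $x$ and $y$ by a path running closely alongside this one. This costs at most two crossings near each intersection point, and at most one more to change sides, so at most $7k'$ in total.

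The rest of the path does not meet $U$. Treating the later components in the same way proves the lemma. \hfill$\Box$

\begin{lemma}\label{l22}
Let a closed disc contain a $1$-intersecting family of arcs that meet its boundary only at their ends. Let $v$ be the total number of ends and intersection points, and let $e$ be the number of ends in the interior of the disc. Then any point $x$ of the disc lying on no arc can be joined to the boundary by a path with $O(\sqrt v+e)$ crossings.
\end{lemma}

\noindent{\bf Proof:}
The arcs form a plane graph with $v$ vertices and at most $2v$ edges. Call the components of its complement in the closed disc regions. The depth of a region is the least number of crossings of a path from $x$ to it. Let $L$ be the least depth of a region meeting the boundary. For $0\le i<L$ let $E_i$ be the set of edges having depth $i$ on one side and $i+1$ on the other. These sets are pairwise disjoint.

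Let $\Omega_i$ consist of the regions of depth at most $i$, together with the edges and vertices incident only with such regions. This set is open and connected, and its closure avoids the boundary of the disc. An end of a maximal subarc in $\Omega_i$ is either one of the $e$ interior ends, or an intersection point incident both with a region of depth at most $i$ and with a deeper one. A point of the second kind is an end of an edge in $E_i$, and at most four subarcs end there. Hence there are at most $e+4|E_i|$ maximal subarcs in $\Omega_i$.

Since $\Omega_i$ contains $x$ and a region of depth $i$, Lemma \ref{l21} gives $i\le 7e+28|E_i|$. Summing over $i<L$ we get $\binom L2\le 7eL+56v$, and so $L=O(\sqrt v+e)$. \hfill$\Box$

\medskip
We use the following form of the planar separator theorem, due to Alon, Seymour and Thomas \cite{AST}; see also Miller \cite{Mi}.

\begin{lemma}\label{l23}
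Let a graph with $v$ vertices, carrying nonnegative weights, be drawn on the sphere without crossings. There is a simple closed curve that meets the drawing only in vertices, passes through $O(\sqrt v)$ of them, and has at most $2/3$ of the total weight strictly on each side.
\end{lemma}

A \emph{frame} for a $1$-intersecting family is a connected plane graph $K$, with at least one edge, that meets the arcs in finitely many points, each a proper crossing of one edge with one arc. The number of these points is the \emph{cost} of $K$. As $K$ is connected, each of its faces is an open disc. We cut the sphere along $K$ and view each face as a closed disc, whose boundary circle is the boundary walk of the face.

The arcs are thereby cut into \emph{pieces}. The number of pieces is the number of arcs plus the cost, and the pieces in each face form a $1$-intersecting family. A piece with both ends on the boundary circle is a \emph{chord}. Every other piece contains an endpoint of an original arc, and is called an \emph{end piece}.

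\begin{lemma}\label{l24}
Consider a $1$-intersecting family of $n\ge1$ arcs and a set $P$ of $m$ points, each of which is an endpoint of an arc or lies on no arc. Let the points have nonnegative weights of sum $1$, and let $r\ge1$. Then there is a frame of cost $O(r(n+\sqrt m))$, avoiding $P$, in which every face containing at least two points of $P$ has weight at most $1/r^2$.

It can be obtained from any given frame of cost at most $2n$ that avoids $P$, by subdividing only faces that contain points of $P$.
\end{lemma}

\noindent{\bf Proof:}
We may assume that $r\le\sqrt m$. Indeed, the case of equal weights and $r=\sqrt m$ gives a frame with at most one point in each face, and this frame works for all weights and all $r$. If no initial frame is given, start with a small closed curve meeting no arc.

We first describe how to split a face $F$ of positive weight. Form a plane graph from the pieces in $F$, taking as vertices their ends, their intersection points and the points of $P$ in $F$. Let $v_F$ be the number of vertices, and let $e_F$ be the number of original endpoints in $F$. Place the disc $F$ in a sphere of its own and apply Lemma \ref{l23}. Around each vertex on the resulting curve draw a tiny circle, and erase the part of the curve inside it. This gives a connected graph $J$ crossing the pieces $O(\sqrt{v_F})$ times. Each component of the complement of $J$ contains at most one point of $P$, or at most $2/3$ of the weight of $F$.

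Add $J\cap F$ to the frame. If $J$ meets the boundary of $F$, the frame stays connected. Otherwise $J$ lies in the interior of $F$, since $F$ cannot be on one side of the separating curve. In this case we also add a path from $J$ to the boundary, given by Lemma \ref{l22}. In both cases the cost grows by $O(\sqrt{v_F}+e_F)$.

We now proceed in rounds. In round $j=1,2,\dots$ split every face that has at least two points of $P$ and weight above $(2/3)^j$. By induction, no such face remains after the round. Stop as soon as $(2/3)^j\le 1/r^2$, and let $c$ be the final cost. In round $j$ at most $(3/2)^j$ faces are split, and they satisfy $\sum v_F=O(n^2+m+c)$ and $\sum e_F\le 2n$. By the Cauchy--Schwarz inequality this round costs $O((3/2)^{j/2}\sqrt{n^2+m+c})$. Summing the geometric series,
$$c=O\big(r\sqrt{n^2+m+c}\big).$$
Hence $c=O(r(n+\sqrt m)+r^2)$. As $r\le\sqrt m$, the lemma follows. \hfill$\Box$

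\medskip
Discs are useful because their chords behave like pseudolines, that is, like unbounded simple curves any two of which meet once and cross there.

\begin{lemma}\label{l25}
After a homeomorphism of the disc, any family of pseudo-segments that are chords of a disc can be extended outside the disc to an arrangement of pseudolines, no three through a point.
\end{lemma}

\noindent{\bf Proof:}
Make the disc round, with the ends of the chords in generic position on its boundary. Extend each chord by the two rays outside the disc of the straight line through its ends. If the ends of two chords alternate, the chords cross once and the rays are disjoint. Otherwise the chords cross an even number of times, and hence are disjoint, while the two lines cross once outside the disc. \hfill$\Box$

\subsection{The labels}

We need two known facts. Goodman \cite{Go} showed that every arrangement of pseudolines is isomorphic to one with $x$-monotone pseudolines. The following duality goes back to the same paper, and in this form it is proved by Agarwal and Sharir \cite{AS}.

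\begin{lemma}\label{l26}
Given finitely many $x$-monotone pseudolines, and finitely many points lying on none of them, one can assign a point $\gamma^*$ to each pseudoline $\gamma$ and a curve $p^*$ to each point $p$ so that the curves $p^*$ are $x$-monotone pseudolines, and $p$ lies above (below) $\gamma$ if and only if $p^*$ passes above (below) $\gamma^*$.
\end{lemma}

An \emph{instance} is a pair $(A,B)$ of disjoint sets of arcs whose union is a family of pseudo-segments. The task is to decide, from the labels of $\alpha\in A$ and $\beta\in B$, whether they cross. The above/below relation between points and $x$-monotone pseudolines is an instance: replace each point, in generic position, by a long vertical segment going down from it, and truncate the pseudolines.

We first bound average lengths. Let $\lambda(a)$ be the least integer for which there is a decoding rule such that every instance with $\min(|A|,|B|)\le a$ has labels whose average length is at most $\lambda(a)$ on $A$, and also on $B$. Clearly $\lambda(a)\le a$.

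\begin{lemma}\label{l27}
There is an absolute constant $C$ so that for all integers $a\ge s\ge2$,
$$\lambda(a)\le C\,(a/s)^{1/3}\,\big(\lambda(s)+\log a\big).$$
\end{lemma}

\noindent{\bf Proof:}
Suppose that $|A|\le|B|=b$; one bit in the labels records which side is the smaller one. Instances with $|A|\le s$ are flagged and handled by the definition of $\lambda(s)$. The decoding described below does not depend on the exact sizes, so we may assume that $|A|=a$. Put $r=(a/s)^{1/3}$. A \emph{word} is a string of $O(\log a)$ bits.

We show how to store $O(ar)$ words in $A$ and $O(br)$ words in $B$ so that what remains to be decided is a collection of instances $(A_i,B_i)$ with
\begin{equation}\label{e2}
\sum|A_i|=O(ar),\qquad \sum|B_i|=O(br),\qquad \sum|A_i||B_i|=O(ab/r^2).
\end{equation}
Each member of $A_i$ stands for a piece or an endpoint of an arc of $A$, and similarly for $B_i$. Anything stored by a piece or an endpoint is written in the label of its arc.

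\medskip\noindent
\emph{The primal cutting.}
Replace each arc of $A$ by $q=\lceil b/a\rceil$ disjoint parallel copies, very close to it. Together with $B$ they form a family of $N\le3b$ pseudo-segments. Apply Lemma \ref{l24} to this family and its $2N$ endpoints, with equal weights. We get $O(br)$ pieces, and at most $6b/r^2$ endpoints in each face.

Now keep one uniformly random copy of each arc of $A$, and identify the arc with this copy. The crossing relation is unchanged. For a face $F$, let $m_F$ and $e_F$ be the numbers of pieces and endpoints of $A$ in $F$, and let $m'_F$ and $e'_F$ be the corresponding numbers for $B$. The expectation of $\sum m_F$ is $O(br/q)=O(ar)$, and that of each $e_F$ is at most $6a/r^2$. Also $\sum m'_F=O(br)$ and $e'_F\le 6b/r^2$. By Markov's inequality we can fix the copies so that
\begin{equation}\label{e3}
\sum_F m_F=O(ar),\qquad \sum_F\big(e_Fm'_F+e'_Fm_F\big)=O(ab/r).
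\end{equation}

Two arcs cross if and only if two of their pieces cross in some face. Only the $O(ar)$ faces containing pieces of $A$ matter. Number them, and choose a starting point on the boundary circle of each. Every piece in such a face stores the number of the face and the type of each of its ends. For each end on the circle it also stores the number of ends of $A$-pieces that precede it. This takes $O(1)$ words, and determines the relative order of any $A$-end and any $B$-end on the circle.

The end pieces of $A$ and of $B$ in a face form one of our new instances. These instances satisfy (\ref{e2}), since $\sum e_Fe'_F=O(ab/r^2)$.

In every other pair of pieces, one is a chord. The other piece crosses it at most once, so it crosses it exactly when its two ends lie on different sides of the chord. For an end on the circle, the side is determined by the stored positions. It remains to determine the side of an endpoint with respect to a chord of the other family.

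\medskip\noindent
\emph{The dual cutting.}
Consider, in one face, the $e\ge1$ endpoints of one family and the $m\ge1$ chords of the other. By Lemma \ref{l25} and Goodman's theorem we may regard the chords as $x$-monotone pseudolines. Each chord stores one bit saying whether the starting point of the circle is on its upper side. Apply Lemma \ref{l26}, perturbing the dual pseudolines if three are concurrent. Merge the dual points lying in a common cell of the dual arrangement. This leaves $O(e^2)$ points, and we weight each by the fraction of the chords that it represents.

Take a rectangle containing all the dual points, such that each dual pseudoline meets its boundary only on the two vertical sides. Truncate the pseudolines just outside it. Starting with the boundary of the rectangle, Lemma \ref{l24} gives a frame $K^*$ of cost $O(er)$, contained in the closed rectangle. A face of $K^*$ with at least two dual points represents at most $m/r^2$ chords.

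Call a face of $K^*$ occupied if it contains a dual point. There are $O(\min(m,e^2))$ occupied faces. Either the chords or the endpoints come from $A$, so this number is $O(a^2)$, and an index of an occupied face fits in a word. Mark a point on the boundary of each occupied face, off the pseudolines. Since $K^*$ is connected, it has a closed walk traversing each edge twice. Number the occupied faces in the order in which this walk first visits their marks.

Each chord stores the number of the face containing its dual point. Consider an endpoint $p$, and suppose that $p^*$ crosses $K^*$ exactly $c_p$ times, so that $\sum c_p=O(er)$. As $j$ increases, the side of $p^*$ on which the $j$th mark lies changes at most $2c_p$ times. Thus $p$ can store this entire function of $j$ in $O(c_p+1)$ words. This settles all chords whose faces are not entered by $p^*$.

The curve $p^*$ enters at most $c_p$ occupied faces. For each of these that contains a single dual point, $p$ stores the number of the face and the side of that point. Each face with at least two dual points gives a new instance, consisting of the chords it represents and the endpoints whose duals enter it.

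In these instances the endpoints occur $O(er)$ times, and each chord occurs at most once. The products of the sizes of their two sides sum to $O(er\cdot m/r^2)=O(em/r)$. Summing over the primal faces and over the two choices of the family supplying the endpoints, and using (\ref{e3}), we obtain (\ref{e2}) and the claimed bounds on the number of words.

\medskip\noindent
\emph{The smaller instances.}
Discard instances with an empty side. Split each $A_i$ into $\lceil|A_i|/s\rceil$ sets of size at most $s$, and pair each of these sets with $B_i$. There are $O(ar)$ resulting instances, and the total size of their $A$-sides is $O(ar)$. The total size of their $B$-sides is at most
$$\sum|B_i|\Big(1+\frac{|A_i|}{s}\Big)=O\Big(br+\frac{ab}{r^2s}\Big)=O(br).$$
Label each of these instances with average length at most $\lambda(s)$ on both sides. Every piece or endpoint stores its labels, each with the number of the instance it belongs to. The decoder uses these labels whenever the two objects share an instance, and otherwise uses the information described above. Making all entries self-delimiting costs a constant factor. The average length on each of $A$ and $B$ is therefore $O(r(\lambda(s)+\log a))$. \hfill$\Box$

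\medskip\noindent
{\bf Proof of Theorem \ref{t11}:}
Put $\rho(a)=\lambda(a)/a^{1/3}$. For large $a$, Lemma \ref{l27} with $s=\lceil\log^3a\rceil$ gives $\rho(a)\le C(\rho(s)+1)$. After $O(\log^*a)$ such steps the argument is bounded by a constant. Hence there is $D=2^{O(\log^*n)}$ with $\lambda(a)\le Da^{1/3}$ for all $a\le n$.

Next we pass from average lengths to maximum lengths. Let $\mu(x)$ be the least fixed label length that suffices for all instances with $|A||B|\le x$, so that $\mu(x)=0$ for $x<1$. For $1\le x\le n^2$, label such an instance with average length at most $\lambda(\lfloor\sqrt x\rfloor)\le Dx^{1/6}$ on both sides. Let $A'\subseteq A$ and $B'\subseteq B$ consist of the arcs whose labels are longer than $100Dx^{1/6}$. Then $|A'|\le|A|/100$ and $|B'|\le|B|/100$. Replace the labels of these arcs by a flag, and handle the pairs involving them by the two instances $(A',B)$ and $(A,B')$. After padding, this gives
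$$\mu(x)\le O(Dx^{1/6})+2\mu(x/100).$$
Since $2\cdot100^{-1/6}<1$, it follows that $\mu(x)=O(Dx^{1/6})$.

Given $n$ pseudo-segments, number them $0,\dots,n-1$. The two halves of each dyadic interval of numbers form an instance, and any two arcs lie on opposite sides of exactly one of these instances. Each arc stores its number and its labels in the instances containing it. The total length is at most
$$\lceil\log n\rceil+\sum_{i\ge0,\ 2^i<n}\mu(4^i)=O(Dn^{1/3}).$$
The upper bound for the speed now follows from (\ref{e1}).

For completeness we recall the construction of \cite{FPS}. Take $\lfloor n/2\rfloor$ points and $\lceil n/2\rceil$ nonvertical lines with $\Omega(n^{4/3})$ incidences. Surround each point by a tiny rectangle, which is met only by the lines through the point and is crossed by them through its vertical sides. Inside it, draw a short vertical segment going up from the point. Reroute each incident line in the rectangle as two straight segments, with a bend either on the short segment or directly below it, as we please. Two lines through the point have opposite orders on the two sides of the rectangle, so for generic bends they still cross exactly once. After truncation and a small perturbation we get $2^{\Omega(n^{4/3})}$ distinct members of $\PP_n$. Together with (\ref{e1}) this gives both lower bounds. \hfill$\Box$

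\subsection{Touching pairs}

The next lemma is a version for discs of the bound of Pach and Sharir \cite{PS} for curves crossing a vertical strip.

\begin{lemma}\label{l28}
A $1$-intersecting family of $m\ge1$ chords of a disc has at most $2m\lceil\log(2m)\rceil$ touching pairs.
\end{lemma}

\noindent{\bf Proof:}
Number the ends $0,\dots,2m-1$ along the circle. For each touching pair choose ends $i<j$, one of each chord, with neither of the two remaining ends between them. Call $i$ and $j$ the left and right ends of the touching. Assign the touching to the smallest dyadic interval containing both.

Fix a dyadic interval, with halves $L$ and $R$, and consider only the touchings assigned to it. We claim that a touching with ends $i\in L$ and $j\in R$ is either the first one with left end $i$ along the chord starting at $i$, or the first one with right end $j$ along the chord starting at $j$. This bounds their number by $|L|+|R|$, and summing over the intervals proves the lemma.

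Suppose that the claim fails for the touching point $z$ of the chords $\alpha$ and $\beta$, starting at $i$ and $j$ respectively. Then some chord $\beta'$ touches $\alpha$ at a point $u$ before $z$, with left end $i$, and some chord $\alpha'$ touches $\beta$ at a point $w$ before $z$, with right end $j$. Let $T$ be the region bounded by the part of the circle from $i$ to $j$ and by the parts of $\alpha$ and $\beta$ leading to $z$.

The right end of the touching at $u$ lies in $R$, and no end of $\alpha$ or $\beta'$ lies between $i$ and it. Hence $\beta'$ is on the same side of $\alpha$ as $T$, and has no end in $L\cap(i,j)$. Follow $\beta'$ from $u$ in both directions until it first returns to the boundary of $T$. It cannot return to $\alpha$, and it meets $\beta$ at most once. We thus get two subarcs in $T$: one, $\beta_1$, ends in $R$, and the other, $\beta_2$, ends in $R$ or on $\beta$. In the same way $\alpha'$ has two subarcs in $T$ starting at $w$: one, $\alpha_1$, ends in $L$, and the other, $\alpha_2$, ends in $L$ or on $\alpha$. In particular $\alpha'\ne\beta'$.

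The ends of $\alpha_1$ and $\beta_1$ alternate on the boundary of $T$, so these subarcs meet, and this is the only common point of $\alpha'$ and $\beta'$. To avoid $\alpha_1$, the subarc $\beta_2$ must end on $\beta$ between $w$ and $z$. To avoid $\beta_1$, the subarc $\alpha_2$ must end on $\alpha$ between $u$ and $z$. But then the ends of $\alpha_2$ and $\beta_2$ alternate as well, giving a second common point, a contradiction. \hfill$\Box$

\begin{lemma}\label{l29}
If a face contains $e$ end pieces and $m$ chords, then at most $m+3e\sqrt m$ touching pairs consist of an end piece and a chord.
\end{lemma}

\noindent{\bf Proof:}
Pull apart the touchings between chords. This can be done away from the end pieces, as no three arcs share a point. Let $\tau$ and $\tau'$ be disjoint subarcs of end pieces. We claim that at most four chords touch both.

Otherwise there are three such chords that either all separate $\tau$ from $\tau'$, or all have $\tau$ and $\tau'$ on the same side. By Lemma \ref{l25} they extend to three pseudolines, which after a homeomorphism are three straight lines forming a triangle. Each of $\tau,\tau'$ lies in the closure of a single cell of these lines, and meets all three of them.

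In the first case the two cells are opposite with respect to all three lines. One of them is then a wedge bounded by two of the lines, and its closure misses the third, which is impossible. In the second case $\tau$ and $\tau'$ lie in the same convex cell. The three touching points of $\tau$ cut the boundary of this cell, viewed as a closed curve on the sphere, into three parts. Since $\tau'$ avoids $\tau$, all its touching points lie in one part. But each part misses one of the lines. This proves the claim.

If two end pieces have a common point, deleting a small neighborhood of it from one of them leaves two subarcs disjoint from the other. So at most eight chords touch any two given end pieces. If the $k$th chord touches $d_k$ end pieces, we get $\sum d_k(d_k-1)\le 8e^2$. By the Cauchy--Schwarz inequality, $\sum d_k\le m+\sqrt{8e^2m}$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{t12}:}
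Let $t(n)$ be the largest number of touching pairs in a $1$-intersecting family of at most $n$ arcs. For $1\le r\le\sqrt n$, apply Lemma \ref{l24} to an extremal family of $n$ arcs and its $2n$ endpoints, with equal weights. If the face $F$ has $m_F$ chords and $e_F$ endpoints, then
$$\sum m_F=O(nr),\qquad \sum e_F=2n,\qquad e_F\le 2n/r^2.$$
By the Cauchy--Schwarz inequality, $\sum e_F\sqrt{m_F}=O(n^{3/2}r^{-1/2})$. Each touching point lies inside a face, so Lemmas \ref{l28} and \ref{l29} give
\begin{equation}\label{e4}
t(n)\le O\big(nr\log n+n^{3/2}r^{-1/2}\big)+\sum_F t(e_F).
\end{equation}
Taking $r=n^{1/3}$ and using $t(e)\le e^2$ we get $t(n)=O(n^{4/3}\log n)$, and in particular $t(n)=O(n^{3/2})$. With this improved estimate, the last sum in (\ref{e4}) is $O(n^{3/2}/r)$ for every $r$. The choice $r=n^{1/3}\log^{-2/3}n$, for large $n$, now yields $t(n)=O(n^{4/3}\log^{1/3}n)$.

The same bound applies to every subfamily. Hence the arcs can be ordered so that each touches $O(n^{1/3}\log^{1/3}n)$ later ones. Let each arc store its own number and the numbers of these later arcs. Pulling all touchings apart leaves a family of pseudo-segments with the same crossing pairs, and we append the labels given for it by Theorem \ref{t11}. The total size is $O(n^{1/3}\log^{4/3}n)$. \hfill$\Box$

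\section{Problems}

It seems likely that the factor $2^{O(\log^*n)}$ in Theorem \ref{t11} can be removed. Chan and Zheng \cite{CZ} removed the analogous factor in Hopcroft's problem, but we do not know how to adapt their methods to a decoder that sees only two labels. We also do not know whether the logarithmic factor in the bound for touching pairs is needed. When every two arcs have a common point, Pach conjectured that there are only $O(n)$ touching pairs; see \cite{AK}. Theorem \ref{t12} applies to this case, but its proof does not use the extra assumption.

The question from \cite{Al} of finding economical representations for intersection graphs of straight segments or discs is not settled here. These families have speed $2^{O(n\log n)}$, so counting does not rule out much shorter labels. For segments, Theorem \ref{t11} shows that the exponent $1/3$ of \cite{CS} holds for purely topological reasons, and the construction of \cite{FPS} shows that any smaller exponent must use more than the fact that two segments cross at most once. Do intersection graphs of segments have labels of size $n^{o(1)}$?

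Finally, it would be interesting to find the exponents of the speed and of the label size for arcs that cross pairwise at most $k$ times, where $k\ge2$ is fixed. The proof of Lemma \ref{l24} extends to such arcs, with constants depending on $k$, but the chords of a face no longer behave like pseudolines.

\end{document}
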